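\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bT}{\mathbf T}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\pa}{\partial}
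\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Black strings and cosmic censorship in de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quantitative form of weak cosmic censorship fails for an open set of smooth initial data for the Einstein vacuum equation with positive cosmological constant in $4+1$ dimensions. For these data, the closure of the region visible from the future conformal boundary either contains an incomplete null geodesic, or admits no time function for which the metric is uniformly bounded in $C^2$. The data contain a long and thin black string, and no symmetry is assumed. Assuming censorship, we show that the string produces a continuum of singular points at infinity whose cosmological horizons have almost the de~Sitter area. The main step in reaching a contradiction is a rigidity theorem for pairs of such horizons, proved by constructing a closed Riemannian Einstein manifold from their intersection.
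\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

We study $(4+1)$-dimensional vacuum spacetimes $(M,g)$ with positive cosmological constant. After scaling, the Einstein equation reads
\begin{equation}
\label{EqEin}
  \Ric(g)=4g.
\end{equation}
The basic solution is de~Sitter space, whose expanding half is $g_\dS=\tau^{-2}(-d\tau^2+dx^2)$, with $\tau>0$ and $x\in\R^4$. Its future conformal boundary $I^+$ is $\{\tau=0\}$. The past $P_q$ of a point $q\in I^+$ is bounded by the \emph{cosmological horizon} $|x-q|=\tau$. All sections of this horizon have area $2\pi^2$; throughout, `area' means $3$-dimensional measure.

In $3+1$ dimensions, Hintz \cite{Hin21} glued Kerr--de~Sitter black holes into finitely many points of $I^+$. His spacetimes display the late time behavior that one hopes to be generic. The conformal boundary has one puncture for each black hole, all singularities are hidden, and the geometry of the visible region stays bounded forever. Near a single slowly rotating black hole, this behavior is stable \cite{HV18,FS24,HV24}. We prove that in $4+1$ dimensions there is an open set of initial data for which no description of this kind exists, whatever final states one allows.

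Let $(M,g)$ be the maximal globally hyperbolic development of smooth initial data $(\Sigma,\gamma,k)$ for \eqref{EqEin}. We write $I^+$ for the set of points at infinity near which $g$ is asymptotically de~Sitter; see \S\ref{SsHI}. For compact $K\subset\Sigma$, the \emph{visible region} over $K$ is
\[
  V_K:=\text{closure of }\bigcup\bigl\{P_q\cap J^+(\Sigma)\colon q\in I^+,\ P_q\cap\Sigma\subset K\bigr\}.
\]

\begin{definition}
\label{DefCens}
$(M,g)$ is \emph{uniformly censored} over $K$ if the following two conditions hold.
\begin{enumerate}
\item\label{ItComplete} Every future inextendible null geodesic contained in $V_K$ is future complete.
\item\label{ItBounded} There are a constant $C$ and a smooth time function $t$ on $M$, with timelike gradient and $t|_\Sigma=0$, such that every $p\in V_K$ is the center of a chart $(-C^{-1},C^{-1})^5$ with $x^0=t-t(p)$ in which
\[
  \|g_{\mu\nu}\|_{C^2}+\|g^{\mu\nu}\|_{C^0}\leq C,\qquad g^{00}\leq-C^{-1}.
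\]
\end{enumerate}
\end{definition}

Condition~\eqref{ItComplete} is the completeness of horizons. Condition~\eqref{ItBounded} says that the visible region has bounded curvature and does not degenerate at small scales. The time function and the charts may be chosen freely, and no decay or convergence is required. Both conditions hold on de~Sitter space and on subextremal Schwarzschild--de~Sitter spacetimes.

Our data are perturbations of an explicit model. For $m>0$, let $r(\rho)$ be the area radius of the Riemannian Schwarzschild metric as a function of the signed distance $\rho$ from its neck. Thus $r(0)=2m$, $r'^2=1-2m/r$, and $r''=m/r^2$. Set
\begin{equation}
\label{EqModel}
  \Omega=[-2m,20]_\rho\times\Sph^2_\theta\times(\R/\ell\Z)_z,\qquad
  \gamma_m=d\rho^2+r^2g_{\Sph^2}+dz^2.
\end{equation}
Since $\gamma_m$ is scalar flat, $(\gamma,k)=(\gamma_m,\gamma_m)$ solves the constraint equations, as in \cite{NYM93}. It describes a black string of length $\ell$ in an expanding universe.

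\begin{thm}
\label{ThmMain}
There is an integer $k_0$ with the following property. Let $m>0$ be sufficiently small, let $\ell$ be sufficiently large depending on $m$, and let $\eps>0$ be sufficiently small depending on both. Suppose that smooth data $(\Sigma,\gamma,k)$ for \eqref{EqEin} contain a copy of $\Omega$ on which
\[
  \|\gamma-\gamma_m\|_{C^{k_0}}+\|k-\gamma_m\|_{C^{k_0}}<\eps.
\]
Then their maximal globally hyperbolic development is not uniformly censored over $\Omega$.
\end{thm}

\begin{cor}
\label{CorClosed}
On the closed manifold $\Sigma=\Sph^2\times\mathbb T^2$, there is a nonempty $C^{k_0}$-open set of smooth solutions of the constraint equations whose developments are not uniformly censored over $\Sigma$.
\end{cor}

\begin{proof}
In \eqref{EqModel}, replace $r$ by the periodic solution of $r'^2=1-2m/r-\delta r^2$ with a minimum at $\rho=0$. This gives a metric $\gamma$ on $\Sph^2\times\mathbb T^2$ with scalar curvature $6\delta$, and $k=(1-\delta/2)^{1/2}\gamma$ solves the constraints. For small $\delta>0$, Theorem~\ref{ThmMain} applies to these data and to all nearby ones. Finally, $V_\Omega\subset V_\Sigma$.
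\end{proof}

We do not determine which of the two conditions fails. In particular, we do not prove that a naked singularity forms in finite time. The open set contains $z$-independent data, for which we expect the string to thin out only as $t\to\infty$.

\subsection{Black strings and naked singularities}

Gregory and Laflamme \cite{GL93} discovered that long black strings with zero cosmological constant are linearly unstable; Collingbourne \cite{Col21} gave a proof. Horowitz and Maeda \cite{HM01} argued that the horizon cannot pinch off at finite affine parameter. The simulations of Lehner and Pretorius \cite{LP10} indicate that it nevertheless reaches zero radius, so that arbitrarily large curvature becomes visible without any fine tuning. A milder failure of censorship, in which visible curvature grows without bound in infinite time, was proposed by Horowitz, Santos and Way \cite{HSW16} for the Einstein--Maxwell system with negative cosmological constant. It was observed numerically by Crisford and Santos \cite{CS17}. Definition~\ref{DefCens} is designed to exclude both kinds of behavior.

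On the rigorous side, vacuum naked singularities were constructed by An and Zhang \cite{AZ18} in higher dimensions, and by Rodnianski and Shlapentokh-Rothman \cite{RSR23} in $3+1$ dimensions. These solutions arise from special data. To our knowledge, Theorem~\ref{ThmMain} is the first proof that a form of weak cosmic censorship fails on an open set of smooth vacuum data.

We do not use the Gregory--Laflamme instability. The mechanism is that the cosmological expansion stretches the string forever, while its horizon cannot break. One does not expect this in $3+1$ dimensions, where the cosmological constant limits the diameter of apparent horizons; see Ida \cite{Ida16} for umbilic data.

\subsection{Singular points at infinity; rigidity of horizons}

The evolution near the string is a large data problem, and we make no attempt to control it. We assume uniform censorship and study the limits $P$ of the sets $P_q$ as $q$ leaves every compact subset of $I^+$. These \emph{singular points} play the role of the punctures in \cite{Hin21}.

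The area of the sections of $\pa P$ is nondecreasing, by Hawking's area theorem in the form proved by Chru\'sciel, Delay, Galloway and Howard \cite{CDGH01}; see also \cite{MKNI98} for cosmological horizons. It is at most $2\pi^2$. For a thin string, it is almost $2\pi^2$ already on $\Sigma$, by a variant of Almgren's convex hull argument \cite{Alm86}. A degree argument shows that there is a singular point at every position along the string.

We use the area in the way that density is used in Federer's dimension reduction. At an accumulation point of singular points, a late time limit contains two distinct non-expanding horizons that are asymptotic to each other in the past. We show that they intersect in a manifold $B$, and that a warped product of $B$ with $\Sph^2$ closes up to an Einstein $5$-manifold of almost maximal volume. By Anderson's gap theorem \cite{And90}, this is the round sphere. It follows that the past of $B$ has constant curvature. A red-shift estimate, in the spirit of \cite{DR09}, and Ringstr\"om's stability theorem \cite{Rin08} then show that the accumulation point was not singular.

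The link between families of non-expanding horizons and the equation of extremal horizons was found by Paw\l owski, Lewandowski and Jezierski \cite{PLJ04}, and extended to higher dimensions in \cite{LSW16}. Those papers treat smooth foliations by horizons, while we only have a pair. The passage to a warped product Einstein metric follows \cite{KK03,HPW12}. To exclude extremal horizons, we use the Killing field of Dunajski and Lucietti \cite{DL23}.

\begin{rmk}
The string has to be thin for this argument. B\"ohm's Einstein metrics \cite{Boh98} are warped products of the above type, and their Lorentzian continuations contain one-parameter families of non-expanding horizons of smaller area.
\end{rmk}

\begin{rmk}
The dimension matters mainly in Proposition~\ref{PropExtremal}. It would be interesting to prove that estimate in all dimensions.
\end{rmk}

\subsection{Outline of the paper}

In \S\ref{SH}, we study the horizons of points at infinity and their late time limits. In \S\ref{SD}, we use the form of the data to bound areas from below and to find singular points. The rigidity theorem is proved in \S\ref{SR}, and Theorem~\ref{ThmMain} in \S\ref{SM}.

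One constant is fixed throughout. By \cite[Theorem~1.2]{And90} (see also \cite[\S4]{Car14}), there is $\eps_0\in(0,\frac16]$ such that every closed Riemannian $5$-manifold with $\Ric=4$ and volume at least $(1-\eps_0)\operatorname{vol}(\Sph^5)$ is the unit sphere. We set
\begin{equation}
\label{EqAstar}
  A_*:=(1-\eps_0)\,2\pi^2.
\end{equation}
The area of a set $F$ is denoted $|F|$.

\section{Horizons of points at infinity}
\label{SH}

We recall the conformal boundary in \S\ref{SsHI}, collect properties of horizons in \S\ref{SsHP}, and take late time limits in \S\ref{SsHL}.

\subsection{The conformal boundary}
\label{SsHI}

A \emph{de~Sitter chart} is an open subset of $M$ with coordinates $(\tau,x)\in(0,\tau_0)\times U$, where $U\subset\R^4$ is open and $\tau$ decreases to the future. We require that the coefficients of $\tau^2g$ and their first $x$-derivatives extend continuously to $\tau=0$, and that $\tau^2g=-d\tau^2+h(x,dx)$ there, with $h$ Riemannian. For $q\in\{0\}\times U$, let $P_q$ be the chronological past of the coordinate line ending at $q$. We identify points with the same past and call the resulting space $I^+$.

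The light cones are Lipschitz in $x$, so $\ol{P_q}$ depends continuously on $q$ in the local Hausdorff sense. By global hyperbolicity, $\ol{P_q}\cap J^+(\Sigma)$ is the union of a cone in the chart and a compact set, locally uniformly in $q$. Moreover, $J^+(y)$ shrinks to $q$ as $y\to q$. Together with the limit curve theorem, this shows:
\begin{equation}
\label{EqEndpoints}
\parbox{0.85\textwidth}{if all future inextendible causal curves from a point end on $I^+$, then their endpoints form a sequentially compact subset of $I^+$.}
\end{equation}

\begin{thm}[Ringstr\"om]
\label{ThmRing}
There is $k_0$ such that the following holds for every $R>1$. Let $D\subset M$ be an acausal spacelike hypersurface, parameterized by the ball of radius $R$ in $\R^4$, whose first and second fundamental forms are both sufficiently close to $dx^2$ in $C^{k_0}$. Then every future inextendible causal curve from the center of $D$ ends at a point $q\in I^+$, and every past inextendible causal curve from $q$ meets $D$.
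\end{thm}

For $R=4$, this follows from \cite[Theorem~2]{Rin08}, applied with vanishing scalar field to the development of $D$; that result covers all curves starting near the center. The general case reduces to it by Cauchy stability, upon evolving for a fixed time.

\subsection{Past sets; area and red-shift}
\label{SsHP}

\emph{For the rest of the paper, we assume that the data are as in Theorem~\ref{ThmMain} and that $(M,g)$ is uniformly censored over $\Omega$.} Write $V=V_\Omega$, and let $\Sigma_t$ denote the level sets of $t$. Put $\bT=\nabla t/g(\nabla t,\nabla t)$, and let $\pr\colon M\to\Sigma$ be the projection along $\bT$. In the coordinates $(t,\pr)$, we have $g=-\mathsf n^2dt^2+\gamma_t$. Distances are measured with $\mathsf n^2dt^2+\gamma_t$.

The set $V$ contains its causal past in $t\geq0$. By the uniform charts, $V\cap\{t\leq T\}$ is compact, and $t\to\infty$ along future inextendible causal curves in $V$. Constants may depend on the constant in Definition~\ref{DefCens}, except where we choose $m,\ell,\eps$, namely in Lemma~\ref{LemmaArc} and in \S\ref{SD}.

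Let $\cI\subset I^+$ be the closed set of all $q$ with $\ol{P_q}\cap\Sigma\subset\{-m\leq\rho\leq15\}$. Let $\cP$ be the space of open past sets $P$ for which $\ol P$ is a local Hausdorff limit of sets $\ol{P_{q_i}}$ with $q_i\in\cI$. This space is compact and metrizable. We call $P$ \emph{singular} if the sequence $q_i$ can be chosen without accumulation point in $I^+$.

The \emph{horizon} $\pa P$ is an achronal Lipschitz hypersurface, and convergence in $\cP$ means locally uniform convergence of these hypersurfaces. Each point of $\pa P$ is the initial point of a future inextendible null geodesic in $\pa P$, called a \emph{generator}; this holds for $P_q$ and passes to limits. Generators are future complete by Definition~\ref{DefCens}\eqref{ItComplete}. We parameterize null geodesics by $t$ and write
\[
  E=d\lambda/dt,
\]
where $\lambda$ is an affine parameter. In $V$, we have $|\frac{d}{dt}\log E|\leq C$.

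\begin{lemma}
\label{LemmaSupport}
Let $P\in\cP$ and $t\geq0$. The set $Q_t(P):=\pr(\ol P\cap\Sigma_t)$ is compact and connected, and it depends continuously on $P$. At each point of $\pa P\cap\Sigma$, the set $Q_0(P)$ is touched from the inside by a ball of locally uniform radius. For every $\delta>0$, it is also touched there from the inside by a smooth hypersurface $S$ with outward mean curvature at most $\tr_Sk+\delta$ at that point.
\end{lemma}

\begin{proof}
This is the support construction of \cite{Gal00}. Let $x\in\pa P\cap\Sigma_t$, and let $p$ lie at affine distance $\lambda$ on a generator from $x$. The generator is achronal beyond $p$, so the past light cone of $p$ is smooth near $x$. It lies in $\ol P$. Fixed $\lambda$ gives the interior ball. By the Raychaudhuri equation, the expansion of the cone at $x$ is at least $-3/\lambda$. For $t=0$, this expansion is $\tr_Sk$ minus the mean curvature, and we may take $\lambda$ large.

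The interior balls show that $\ol P\cap\Sigma_t$ is the closure of $P\cap\Sigma_t$, which gives continuity. The set $P_q\cap\Sigma_t$ is connected, since the connected set $P_q\cap\{t'\geq t\}$ retracts onto it along $\bT$. Connectedness passes to limits.
\end{proof}

Let $A_P(t)=|\pa P\cap\Sigma_t|$, and let $\mu_P$ be the measure on $\pa P$ obtained by integrating the area measures of the sections in $t$. Since $\pa P$ is null almost everywhere, the coarea formula shows that $\mu_P$ is the restriction of the $4$-form $*dt$, up to sign. Hence $\mu_P$ is weakly continuous under uniform convergence of horizons and metrics. Also, since $\nabla t$ is uniformly transversal to $\pa P$,
\begin{equation}
\label{EqDensity}
  \mu_P(B_\delta(x))\geq c\,\delta^4\qquad\text{for }x\in\pa P\cap V\text{ and small }\delta.
\end{equation}

\begin{lemma}
\label{LemmaArea}
Let $P\in\cP$ and $0\leq t<t'$. If $F\subset\pa P\cap\Sigma_t$ is compact, then the set of points of $\Sigma_{t'}$ on generators from $F$ has area at least $|F|$. In particular, $A_P$ is nondecreasing. Moreover,
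\[
  A(P):=\lim_{t\to\infty}A_P(t)\leq2\pi^2.
\]
\end{lemma}

\begin{proof}
The area theorem \cite[Theorem~1.1]{CDGH01} concerns horizons with future complete generators on which the null energy condition holds. It states that if $S_1,S_2$ are intersections of the horizon with achronal spacelike $C^2$ hypersurfaces, and $S_1\subset J^-(S_2)$, then $|S_1|\leq|S_2|$. Applying it to open neighborhoods gives the first claim.

For $P=P_q$, we may also take $S_2=\pa P\cap\{\tau=\tau_1\}$ in a de~Sitter chart. Under dilations about $q$, the metric and the horizon converge uniformly to those of de~Sitter space. So the average of $|S_2|$ over a unit interval in $\log\tau_1$ tends to $2\pi^2$ as $\tau_1\to0$. The bound extends to $\cP$ by the continuity of $\mu_P$.
\end{proof}

It follows from \eqref{EqDensity} that $\pa P\cap\Sigma_t$ contains only boundedly many $\delta$-separated points. Its connected subsets therefore have uniformly bounded diameter.

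\begin{lemma}
\label{LemmaArc}
There is $d_0$, depending only on $m$, such that for $\ell>d_0$ and small $\eps$, the set $z(Q_0(P))$ is an arc of length at most $d_0$ for all $P\in\cP$.
\end{lemma}

\begin{proof}
Repeat the preceding argument with $t$ replaced by the Lorentzian distance from $\Sigma$, in a thin slab over $\{-\frac32m\leq\rho\leq16\}$. By Cauchy stability, the thickness and the geometry of this slab can be bounded in terms of $m$ alone. Hence $\pa P\cap\Sigma$ is covered by a number of unit balls depending only on $m$. Every $\rho$-line meeting $Q_0$ meets $\pa P\cap\Sigma$, and $Q_0$ is connected.
\end{proof}

We take $\ell>10d_0+10$, and let $Z(P)\in\R/\ell\Z$ be the right endpoint of this arc. The function $Z$ is continuous on $\cP$.

Given $P$, let $\Omega'\subset\Omega$ be the part over the arc of length $\ell/2$ centered at $Z(P)$. Let $O_t$ be the component of $\Omega'\setminus Q_t$ containing the connected set $\pa\Omega'$. The \emph{outer horizon} $N_t=N_t(P)$ is the subset of $\pa P\cap\Sigma_t$ lying over the boundary of $O_t$ in $\Omega'$.

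\begin{lemma}
\label{LemmaOuter}
The set $N_t$ is connected. Generators from $N_t$ lie in $N_{t'}$ at all times $t'>t$. In particular, $|N_t|$ is nondecreasing.
\end{lemma}

\begin{proof}
The space $\Omega'$ is simply connected, hence unicoherent. So each complementary component of the continuum $Q_t$ has connected boundary.

A future causal curve starting in $\Sigma_t$ over $O_t$ stays outside $\ol P$. The sets $Q_t$ decrease in $t$, so up to time $t'$ its projection avoids $Q_{t'}$. Thus it ends over $O_{t'}$, provided that it stays over $\Omega'$. Generators from $N_t$ are limits of such curves.
\end{proof}

The \emph{height} of a point $y\in V$ above $P$ is the least $u\geq0$ such that the backward flow of $\bT$ for time $u$ takes $y$ into $\ol P$. We truncate heights at a small constant $\delta_0$. The next lemma says that red-shifted null geodesics move away from any horizon in their past.

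\begin{lemma}
\label{LemmaEscape}
Suppose that the height $u(t)$ of a null geodesic in $V$ above $P\in\cP$ is at most $\delta<\delta_0$ on $[t_1,t_2]$. Then
\[
  u(t_1)\leq Ce^{C\delta(t_2-t_1)}\frac{E(t_1)}{E(t_2)}\,u(t_2).
\]
\end{lemma}

\begin{proof}
We may assume $u(t_1)>0$; then $u>0$ at all later times. Write the geodesic as $(t,x(t))$. For fixed $t$, put $G(\sigma)=|\dot x(t)|_{\gamma_\sigma}/\mathsf n(\sigma,x(t))$. Then $G(t)=1$, and $|G''|\leq C$ on $[t-\delta_0,t]$. The geodesic equation for the momentum $\mathsf n^2/E$ conjugate to $t$ gives $G'(t)=\frac{d}{dt}\log(E/\mathsf n^2)$.

The Lipschitz curve $(t-u(t),x(t))$ lies in the achronal set $\pa P$. Hence $1-\dot u\leq G(t-u)$ almost everywhere, and so $\frac{d}{dt}\log(u\,\mathsf n^2/E)\geq-Cu$. Integrating gives the claim.
\end{proof}

\subsection{Late time limits}
\label{SsHL}

Let $p_j\in V$ with $t_j=t(p_j)\to\infty$. We apply the Cheeger--Gromov construction \cite[Chapter~11]{Pet16} to a uniform neighborhood of $V$, with base points $p_j$ and time functions $t-t_j$. A subsequence converges to a \emph{limit spacetime} $(M_\infty,g,t)$. This is a $C^{2,1}$ manifold with a $C^{1,1}$ solution of \eqref{EqEin}. The pulled back metrics $g_j$ are bounded in $C^{1,1}$ and converge in $C^1$, so geodesics converge. All limits of points of $V$ have uniform charts. For causality theory at this regularity, see \cite{KSSV14}.

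\begin{rmk}
\label{RmkWeak}
The curvature of $g$ is defined only almost everywhere, but one can compute with it on a hypersurface as follows. Along a subsequence, the restrictions of the curvature tensors of the $g_j$ converge weakly to a bounded tensor $R$. It has the usual symmetries, and its Ricci tensor is $4g$. If $X,Y$ are tangent to the hypersurface, then $R(X,Y)$ is the curvature of the pullback of the connection of $g$, since it involves only tangential derivatives of the Christoffel symbols. The same holds for averages of curvature tensors across layers that shrink to the hypersurface in $C^1$.
\end{rmk}

We call a sequence $(P_j,t_j)$, with $P_j\in\cP$, \emph{pinched} if $A_{P_j}(t_j+T)-A_{P_j}(t_j-T)\to0$ for every $T$. This holds, for example, if $P_j$ does not depend on $j$. Along a subsequence, the $P_j$ converge to a past set $P_\infty\subset M_\infty$.

\begin{prop}
\label{PropLimit}
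For a pinched sequence, every component $\cH$ of $\pa P_\infty$ is a totally geodesic null hypersurface with uniform $C^{2,1}$ bounds. Its generators identify it with $\R_t\times S$, where $S$ is a closed connected $3$-manifold.
\end{prop}

\begin{proof}
Fix $T>0$. For subsets $F,G$ of a horizon, let $\Phi F$ be the set reached from $F$ along generators in time $T$. Let $\Psi G$ be the set of points from which some generator reaches $G$ in time $T$. Lemma~\ref{LemmaArea} gives $\mu_{P_j}(F)\leq\mu_{P_j}(\Phi F)$. Apply this to the complement of $\Psi G$ in a slab and use the pinching; this gives $\mu_{P_j}(G)\leq\mu_{P_j}(\Psi G)+o(1)$. Limits of generators are generators. Passing to the limit on small neighborhoods, we get
\[
  \mu(F)\leq\mu(\Phi F),\qquad \mu(G)\leq\mu(\Psi G)
\]
for compact $F,G\subset\pa P_\infty$, where $\mu=\mu_{P_\infty}$.

By \eqref{EqDensity} and the second inequality, every point of $\pa P_\infty$ is an interior point of a generator. This generator is unique by achronality. Thus the generators define a flow, and it preserves $\mu$. The hypersurface is touched on both sides by light cones of uniform size, so it is $C^{1,1}$. Its sections are compact by \eqref{EqDensity} and the area bound.

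Let $\beta\in L^\infty$ be the null second fundamental form of $\cH$ on the section $S=\cH\cap\Sigma_0$. Flow $S$ along its null normal geodesics for $g_j$, and let $J_j$ be the area element at time $t$. These flows are uniformly Lipschitz and converge uniformly. Hence the pullbacks of $*dt$ converge weakly, which means $J_j\rightharpoonup1$. On the other hand, the Raychaudhuri equation for the smooth vacuum metrics $g_j$ gives
\[
  J_j=1+(\tr\beta_j)\lambda+\tfrac12\bigl((\tr\beta_j)^2-|\beta_j|^2\bigr)\lambda^2+O(t^3),\qquad\lambda=t+O(t^2),
\]
uniformly in $j$, and $\beta_j\to\beta$ uniformly. The first order term gives $\tr\beta=0$, and then the second order term gives $\beta=0$. This holds on every section. So the second derivatives of a graphing function of $\cH$ are Lipschitz functions of its $1$-jet, and the claim follows.
\end{proof}

We call such an $\cH$ a \emph{limit horizon}. Its sections $\cH_t$ all induce the same metric $h$ on $S$, and we call $|S|$ its area. By a diagonal argument, any sequence of pointed limit horizons subconverges to a limit horizon. Two limit horizons in the same spacetime that are tangent at one point are equal, since they are closed, connected and totally geodesic.

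\section{Singular points along a thin string}
\label{SD}

\subsection{A lower bound for the area}

\begin{prop}
\label{PropLower}
If $m$ and then $\eps$ are sufficiently small, then for every $P\in\cP$, the set $Q_0(P)$ is disjoint from $\{\rho=-m\}$, and $|N_0(P)|\geq A_*$.
\end{prop}

\begin{proof}
By Lemma~\ref{LemmaSupport}, no hypersurface with outward mean curvature at least $4$ can touch $Q_0$ from the outside. The hypersurface $\rho=-m$, with normal $-\pa_\rho$, has mean curvature comparable to $1/m$. This proves the first claim.

For the second, we touch $Q_0$ by level sets of nearly linear functions, bent so that contact near the string is impossible. Fix a small $\delta>0$, and a cutoff $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $\xi=(\xi',\xi_4)\in\Sph^3$ with $|\xi_4|\geq\delta$, define on $\Omega'$
\[
  f_\xi=\xi_4z+\zeta(\rho/m)\,r\,\xi'\cdot\theta+w,\qquad w=\delta\sqrt r.
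\]
Let $\Gamma$ be the compact set of points at which some $f_\xi|_{Q_0}$ attains its maximum. From such a point, one of the two $z$-rays avoids $Q_0$. Hence $\Gamma\subset N_0$.

\emph{Contact near the string.} We compute with $\gamma_m$; the resulting strict inequalities persist for small $\eps$. Write $w_r=\delta/(2\sqrt r)$. The Hessian of $w$ has the eigenvalue $w_r(m/r^2-r'^2/(2r))$ along $\pa_\rho$, the eigenvalue $w_rr'^2/r$ along $\Sph^2$, and the eigenvalue $0$ along $\pa_z$. Its trace on the orthogonal complement of a unit vector $\nu$ is therefore at least
\begin{equation}
\label{EqConvex}
  \frac{w_r}{r}\Bigl(\frac mr\nu_z^2+\frac{r'^2}2\Bigr).
\end{equation}
The remaining terms of $f_\xi$ have bounded gradient and Hessian $O(mr'^2/r^2)$. For $m\ll\delta^2$, this is absorbed by half of \eqref{EqConvex}. The level sets of $f_\xi$ thus have mean curvature
\[
  H\geq\frac{w_r}{r|\nabla f_\xi|}\Bigl(\frac mr\frac{\delta^2}{|\nabla f_\xi|^2}+\frac{r'^2}4\Bigr),\qquad
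  |\nabla f_\xi|\leq C+w_r|r'|.
\]
If $4m\leq r\leq c\delta^{2/3}$ with $c$ small, then $r'^2\geq\frac12$, and $H>4$. Suppose $r\leq4m$, so that $w_r$ is comparable to $\delta m^{-1/2}$. If $w_r|r'|\leq1$, then $H\geq c\delta^2w_r/m$. Otherwise $H\geq c|r'|/m\geq c/(mw_r)$. Both bounds tend to infinity as $m\to0$. Hence $\Gamma\subset\{r\geq c\delta^{2/3}\}$ for small $m$.

\emph{The area of $\Gamma$.} In this region, $\gamma$ converges in $C^1$ to the Euclidean metric in the coordinates $(r\theta,z)$ as $m,\eps\to0$. We now use the Euclidean metric. We have $|\nabla w|\leq C\delta^{2/3}$, and $\nabla^2w$ has nonnegative trace on every hyperplane.

At points of $\Gamma$, the set $Q_0$ is touched by balls of uniform size from both sides. So $\Gamma$ lies in a $C^{1,1}$ hypersurface, with outward normal $\nu$. Almost everywhere on $\Gamma$, its second fundamental form $\mathrm{II}$ lies between that of the level set and those of the inner supports in Lemma~\ref{LemmaSupport}. In particular, $\mathrm{II}$ is bounded in terms of $\delta$, and $\tr\mathrm{II}\leq3+\delta$ for small $m,\eps$.

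The contact condition $\xi+\nabla w=b\nu$, with $b>0$, determines $b=1+O(\delta^{2/3})$ and $\xi$ as Lipschitz functions on $\Gamma$. The tangential part of $d\xi$ is $b\,\mathrm{II}-\nabla^2w|_{\nu^\perp}$. It is nonnegative because $f_\xi$ has a maximum, and its trace is at most $b(3+\delta)$. Since $\xi\cdot\nu=1+O(\delta^{2/3})$, the inequality of arithmetic and geometric means bounds the Jacobian of $\xi\colon\Gamma\to\Sph^3$ by $1+O(\delta^{2/3})$. The image contains $\{|\xi_4|\geq\delta\}$. Therefore $|\Gamma|\geq(1-C\delta^{2/3})2\pi^2\geq A_*$ for small $\delta$.
\end{proof}

\subsection{Existence of singular points}

\begin{prop}
\label{PropSingular}
There is a connected subset $\cP_0\subset\cP$ which contains, for every $c\in\R/\ell\Z$, a singular $P$ with $Z(P)=c$.
\end{prop}

\begin{proof}
If the integral curve of $\bT$ from $x\in\Sigma$ ends on $I^+$, call its endpoint $q(x)$. Working in de~Sitter charts, one sees that $q$ is continuous on an open domain. One also sees that if $x_i\to x$ and $q(x_i)\to q_0\in I^+$, then $q(x)$ is defined and equals $q_0$.

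Let $\Omega_1=\{-m\leq\rho\leq10\}$. For small $m,\eps$, Theorem~\ref{ThmRing} applies to the balls of radius $4$ centered on $\{\rho=10\}$. Thus $q(x)$ is defined on $\{\rho=10\}$, and any set $\ol{P_q}\cap\Sigma$ meeting $\{\rho=10\}$ lies in $\{5<\rho<15\}$. By connectedness and Proposition~\ref{PropLower}, if $x\in\Omega_1$ and $q(x)\in\cI$, then $\ol{P_{q(x)}}\cap\Sigma\subset\{-m<\rho<15\}$. The set of such $x$ is therefore open in $\Omega_1$ and disjoint from $\{\rho=-m\}$. Let $U$ be its component containing $\{\rho=10\}$, and let $\cP_0$ be the closure of $\{P_{q(x)}\colon x\in U\}$.

Write $Z(x)=Z(P_{q(x)})$. This is within $d_0$ of $z(x)$, so $Z$ has degree one on the $z$-circles in $\{\rho=10\}$. Suppose that $F=\{x\in U\colon Z(x)=c\}$ is compact. On $U\setminus F$, let $\vartheta\in(0,1)$ represent $(Z-c)/\ell$. Choose a cutoff $\zeta$ with compact support in $U$ which equals $1$ near $F\cup\{\rho=10\}$. Then $\zeta\vartheta\bmod1$ extends by zero to a continuous map $\Omega_1\to\R/\Z$. It has degree one on a $z$-circle in $\{\rho=10\}$, and it is constant on a $z$-circle in $\{\rho=-m\}$. This is impossible, since the two circles are homotopic.

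Hence there are $x_i\in F$ converging to a point of $\Omega_1\setminus U$. Since $\cI$ is closed, the points $q(x_i)$ have no accumulation point in $I^+$. Any subsequential limit of $P_{q(x_i)}$ is as required.
\end{proof}

\section{Rigidity of limit horizons}
\label{SR}

\subsection{Structure equations}

Let $\cH=\R_t\times S$ be a limit horizon. Let $L=\pa_t$ be its generator, and let $X,Y$ be $t$-independent vector fields on $S$. The induced connection has the form
\[
  \nabla_LL=\kappa L,\qquad \nabla_XL=\omega_t(X)L,\qquad \nabla_XY=\nabla^h_XY+\chi_t(X,Y)L,
\]
where $\kappa,\omega_t,\chi_t$ are uniformly bounded and uniformly Lipschitz. We recall the standard consequences of \eqref{EqEin}, see \cite{LP05}, using Remark~\ref{RmkWeak}.

First, $0=\Ric(L,X)=(\pa_t\omega_t-d\kappa)(X)$. Second, $R(L,X)Y=\varrho(X,Y)L$, where
\[
  \varrho=\pa_t\chi_t+\kappa\chi_t-\nabla^h\omega_t-\omega_t\otimes\omega_t,
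\]
and tracing the curvature in a null frame gives
\begin{equation}
\label{EqRho}
  4h(X,Y)=\Ric_h(X,Y)+\varrho(X,Y)+\varrho(Y,X).
\end{equation}
For a $1$-form $\omega$ and a function $f$ on $S$, with $\nabla^s$ the symmetrized derivative, define
\[
  \cE[\omega]=\nabla^s\omega+\omega\otimes\omega+\tfrac12(4h-\Ric_h),\qquad
  D_\omega f=\nabla^2f+\omega\otimes df+df\otimes\omega+f\,\cE[\omega].
\]
Then $\pa_t\chi_t+\kappa\chi_t=\cE[\omega_t]$, and $D_\omega f=f\,\cE[\omega+d\log f]$ for $f>0$.

The function $E=d\lambda/dt$ on $\cH$ solves $\pa_tE=\kappa E$. We may prescribe $E|_{t=0}$ to be any positive $C^{1,1}$ function. The equations above then say that
\begin{equation}
\label{EqStructure}
  \omega:=\omega_t-d\log E\ \text{ is independent of }t,\qquad \pa_t(E\chi_t)=D_\omega E.
\end{equation}
If $E|_{t=0}=1$, then $d\log E=\omega_t-\omega_0$ is uniformly bounded and uniformly Lipschitz. In particular, the values of $E$ on any one section are uniformly comparable.

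\subsection{Extremal horizons have small area}

The equation $\cE[\omega]=0$ is the equation of extremal horizons.

\begin{prop}
\label{PropExtremal}
Let $S$ be a closed connected $3$-manifold with a $C^{1,1}$ metric $h$. If $\cE[\omega]=0$ for a Lipschitz $1$-form $\omega$, then $|S|\leq4\pi\bigl(1+\frac{\pi}{8\sqrt2}\bigr)<\frac56\cdot2\pi^2$. In particular, $|S|<A_*$.
\end{prop}

\begin{proof}
The equation and its contracted Bianchi identity form an elliptic system for $(h,\omega)$ in harmonic coordinates, so both are smooth. We may assume that $S$ is orientable. By \cite[Theorem~1.1]{DL23}, there is a function $a>0$ such that $K=2a^2(d\log a-\omega)$ is dual to a Killing field, possibly zero. Substituting,
\[
  \Ric_h=4h+2a^{-1}\nabla^2a+\tfrac12a^{-4}K\otimes K\geq4h+2a^{-1}\nabla^2a.
\]
Normalize $\max a=1$. Consider a unit speed geodesic from a maximum point of $a$, up to its cut point, and let $y^2$ be the volume density of polar coordinates along it. It suffices to show $\int y^2\leq1+\frac{\pi}{8\sqrt2}$.

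The Riccati inequality gives $y''/y+a''/a\leq-2$. Put $\xi=ya$, $\zeta=y/a$, $u=\xi'/\xi$, and $w=\zeta'/\zeta$. Then
\begin{equation}
\label{EqRiccati}
  u'\leq-\tfrac12(4+u^2+w^2),
\end{equation}
so $u$ decreases from $+\infty$. The function $v=\zeta u$ starts at $1$.

Suppose first that $u\geq0$. By \eqref{EqRiccati}, $\zeta(u+\sqrt{4+u^2})$ is nonincreasing. It starts at $2$, so $\zeta\leq1$. Also by \eqref{EqRiccati}, $v'\leq-2\zeta$. Since $\xi\xi'=a^4\zeta v\leq\zeta v$, we get $v^2+2\xi^2\leq1$. Therefore
\[
  \int_{\{u\geq0\}}y^2=\int_{\{u\geq0\}}\xi\zeta\leq\frac12\int_0^1\sqrt{\frac{1-v^2}2}\,dv=\frac{\pi}{8\sqrt2},
\]
and $y^2=\xi\zeta\leq1/\sqrt2$ when $u=0$.

For $u\leq0$, put $b=\sqrt{u^2+2}$ and $F=u+b=2/(b-u)$. Using \eqref{EqRiccati} and maximizing in $w$,
\[
  (y^2F)'=y^2F\Bigl(u+w+\frac{u'}b\Bigr)\leq y^2F\Bigl(u-\frac1b\Bigr)\leq-y^2.
\]
The last inequality is equivalent to $u(u+b)\leq0$. Since $F=\sqrt2$ at $u=0$, we get $\int_{\{u\leq0\}}y^2\leq1$.
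\end{proof}

We draw two consequences.

\begin{lemma}
\label{LemmaThree}
There is $T_0$ such that, on every generator of a limit horizon of area at least $A_*$,
\[
  \max\bigl(E(t-T_0),E(t+T_0)\bigr)\geq4E(t).
\]
\end{lemma}

\begin{proof}
We may take $t=0$ and $E|_{t=0}=1$. Let $F_T=\int_{-T}^TE\,dt$. The forms $\omega+d\log F_T$ have uniformly bounded Lipschitz norm. By Proposition~\ref{PropExtremal} and compactness, $\|\cE[\omega+d\log F_T]\|_{L^\infty}\geq c>0$. On the other hand, \eqref{EqStructure} gives $D_\omega F_T=[E\chi_t]_{-T}^T$. Since $E$ is comparable across generators, we obtain
\[
  F_T\leq C\bigl(E(T)+E(-T)\bigr)=C\,\pa_TF_T
\]
on each generator. As $F_1\geq c$, both $F_T$ and $\pa_TF_T$ grow exponentially in $T$.
\end{proof}

\begin{lemma}
\label{LemmaMeet}
Let $\cH,\cH'$ be limit horizons in the same spacetime, and let $\cH$ have area at least $A_*$. Suppose that a generator of $\cH$ stays within distance $\delta$ of $\cH'$ for $|t|\leq1$. If $\delta$ is sufficiently small, then in this slab $\cH'$ is a graph over $\cH$, whose $C^2$ norm tends to $0$ with $\delta$, and the two horizons intersect.
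\end{lemma}

\begin{proof}
Take a sequence of pairs $(\cH_i,\cH_i')$ with $\delta_i\to0$, and pass to a limit. The two limits share a null geodesic. They are therefore tangent, and so they are one horizon $\cH$. This proves the first claim.

Suppose that $\cH_i$ and $\cH_i'$ are disjoint in the slab. Choose a collar coordinate $n$ for $\cH$ and local coordinates $x^a$ along $\cH$. Both horizons are graphs $n=w(x)$ of solutions of
\[
  \pa_a\pa_bw=-(dn-dw)\bigl(\Gamma_i(\pa_a+\pa_aw\,\pa_n,\ \pa_b+\pa_bw\,\pa_n)\bigr),
\]
where $\Gamma_i$ denotes the Christoffel symbols. The difference $\psi_i>0$ of the two solutions satisfies a linear system with bounded coefficients, so $|\pa^2\psi_i|\leq C(|\pa\psi_i|+\psi_i)$. After normalization, a subsequence converges in $C^1$ to a nonnegative $C^{1,1}$ function whose $1$-jet vanishes nowhere. This limit is positive for $|t|<1$.

All coefficients of the linear system converge uniformly, except for the average of $\pa_n\Gamma_i$ between the two graphs. We express this average by curvature and tangential derivatives of $\Gamma_i$; it then converges weakly by Remark~\ref{RmkWeak}. Thus we obtain a transversal vector field $J$ along $\cH$ which solves the usual linearized equations for totally geodesic null hypersurfaces:
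\[
  g\bigl(\nabla^2_{X,Y}J+R(J,X)Y,L\bigr)=0,\qquad g(\nabla_LJ,L)=0.
\]
Put $\psi=g(J,L)$, which has a sign. For $X,Y$ tangent to $S$, we have $g(\nabla_XJ,L)=(d\psi-\psi\omega_t)(X)$ and $g(R(J,X)Y,L)=\psi\varrho(Y,X)$. By \eqref{EqRho}, the linearized equations give $D_{-\omega_t}\psi=0$ for almost every $t$. This contradicts Proposition~\ref{PropExtremal}.
\end{proof}

\subsection{Pairs of horizons}

We call a limit horizon \emph{red-shifted} if for some $c>0$, on all generators,
\begin{equation}
\label{EqRedshift}
  E(t')\geq c\,e^{c(t'-t)}E(t),\qquad t'\geq t.
\end{equation}
In this case, put $f_t=\int_{-\infty}^tE$, and normalize $E$ so that $f_0=1$. Integrating \eqref{EqStructure} gives $E\chi_t=D_\omega f_t$. At $t=0$, this shows that $\cE[\omega]$ is Lipschitz. It then shows that the affine parameter $\lambda=f_t(x)\in(0,\infty)$ is a $C^{2,1}$ function on $\cH$. In the coordinates $(\lambda,x)$, the connection is
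\begin{equation}
\label{EqAffine}
  \nabla\pa_\lambda=\omega\otimes\pa_\lambda,\qquad \nabla_XY=\nabla^h_XY+\lambda\,\cE[\omega](X,Y)\,\pa_\lambda.
\end{equation}
The graph $\lambda=\varphi(x)$ thus has second fundamental form $(D_\omega\varphi)\pa_\lambda$. This construction only needs \eqref{EqRedshift} for $t'\ll0$, except that the range of $\lambda$ may then be bounded.

\begin{thm}
\label{ThmRigid}
Let $\cH$ be a red-shifted limit horizon of area at least $A_*$. Let $\cH'\neq\cH$ be a limit horizon in the same spacetime, and suppose that the distance from some generator of $\cH$ to $\cH'$ tends to $0$ as $t\to-\infty$. Then $\cH$ has area $2\pi^2$. Moreover, $\cR=I^-(\cH\cap\cH')$ is nonempty and simply connected, has constant curvature $1$, and has boundary in $\cH\cup\cH'$.
\end{thm}

\begin{proof}
By Lemma~\ref{LemmaMeet}, $\cH'$ converges to $\cH$ in $C^2$ as $t\to-\infty$. Hence it satisfies \eqref{EqRedshift} for $t'\ll0$, with a smaller $c$. We use primes for objects on $\cH'$. By the same lemma, $B=\cH\cap\cH'$ is nonempty. The intersection is transversal, so $B$ is a totally geodesic spacelike $3$-manifold.

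A generator of one horizon meets the other, which is achronal, at most once. So $B$ projects isometrically onto open subsets of $S$ and of $S'$. Over these, it is the graph of positive functions $\varphi$ and $\varphi'$ with
\[
  D_\omega\varphi=0,\qquad D_{\omega'}\varphi'=0.
\]

\emph{Step 1: the boundary of $B$.} We have $|\nabla^2\varphi|\leq C(|d\varphi|+\varphi)$. So along a curve of finite length in $B$, the quantity $|d\varphi|+\varphi$ stays bounded above and below. The same holds for $\varphi'$. Since $B$ is closed in $\cH$, such a curve can fail to have an endpoint in $B$ only if $\varphi\to0$. In that case $t\to-\infty$ and $\varphi'\to0$.

Let $B_0$ be a component of $B$. The flow of $\nabla\varphi/|\nabla\varphi|^2$ exhibits its metric completion $\ol{B_0}$ as a $C^{1,1}$ manifold with boundary, with defining function $\varphi$. The boundary is nonempty. Otherwise $\varphi$ would be a positive solution on all of $S$, contrary to Proposition~\ref{PropExtremal}.

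\emph{Step 2: there is no rotation.} On $B_0$, put
\[
  \alpha=\omega+d\log\varphi,\qquad\alpha'=\omega'+d\log\varphi',\qquad a^2=-g(\pa_\lambda,\pa_{\lambda'})\,\varphi\varphi'.
\]
Then $\cE[\alpha]=\cE[\alpha']=0$; in particular, $h,\alpha,\alpha'$ are smooth in harmonic coordinates on $B_0$. By \eqref{EqAffine}, $d\log|g(\pa_\lambda,\pa_{\lambda'})|=\omega+\omega'$. Hence $\alpha+\alpha'=2\,d\log a$. For $K=a^2(\alpha-\alpha')$, this gives
\[
  \nabla^sK=a^2\bigl(\cE[\alpha]-\cE[\alpha']\bigr)=0.
\]
Moreover, $K$ is a locally bounded multiple of $\varphi\varphi'(\omega-\omega')+\varphi'd\varphi-\varphi\,d\varphi'$, so it tends to $0$ at the boundary. The pairing of $K$ with the velocity of a geodesic is constant. From points near the boundary, an open set of geodesics reaches the boundary. Hence $K=0$ there, and thus on all of $B_0$. We conclude that
\begin{equation}
\label{EqStatic}
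  \omega=d\log(a/\varphi),\qquad\omega'=d\log(a/\varphi'),\qquad\Ric_h=4h+2a^{-1}\nabla^2a.
\end{equation}

\emph{Step 3: an Einstein manifold.} By \eqref{EqStatic} and the contracted Bianchi identity, $a\Delta a+|\nabla a|^2+4a^2$ is constant, where $\Delta=\tr\nabla^2$; see \cite{KK03}. The function $b=a/\varphi$ is positive and $C^{1,1}$ on $\ol{B_0}$. So the constant equals the boundary value of $|\nabla a|^2$, which is positive. Scale $a$ so that
\begin{equation}
\label{EqMu}
  a\Delta a+|\nabla a|^2+4a^2=1.
\end{equation}
Equations \eqref{EqStatic} and \eqref{EqMu} say that $h+a^2g_{\Sph^2}$ has $\Ric=4$.

Let $X$ be the completion of this warped product, in which $\Sph^2$ collapses over the boundary. Use the collar from Step~1, and let $x\in\R^3$ have polar coordinates $\varphi$ and $\Sph^2$. The metric becomes
\[
  b^2dx^2+\bigl(|\nabla\varphi|^{-2}-b^2\bigr)d\varphi^2+h_\varphi,
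\]
where $h_\varphi$ is the metric on the level sets. The middle coefficient is Lipschitz and vanishes at $\varphi=0$. So the metric on $X$ is Lipschitz. It is Einstein off a submanifold of codimension $3$, hence weakly Einstein, hence smooth in harmonic coordinates. By Myers' theorem, $X$ and $\ol{B_0}$ are compact. Integrating \eqref{EqMu} gives
\begin{equation}
\label{EqVol}
  \operatorname{vol}(X)=4\pi\int_{B_0}a^2=\pi|B_0|.
\end{equation}

\emph{Step 4: $B$ is connected, and $|S|=2|B|$.} For $t\ll0$, identify $\cH'_t$ with $\cH_t=S$ by its representation as a graph. Then $S$ is the disjoint union of three sets: the nonempty set $B\cap\Sigma_t$, the set $S_t^-$ where $\cH_t$ lies on the past side of $\cH'$, and the set $S_t^+$ where $\cH'_t$ lies on the past side of $\cH$.

We claim that $S_t^-=\{\varphi>f_t\}$. The inclusion $\supset$ is clear. Conversely, join a point of $S_t^-$ to $B\cap\Sigma_t$ by a shortest path. Near $B\cap\Sigma_t$, the function $\varphi$ is defined and exceeds $f_t$ along the path, by transversality. This persists along the whole path. Indeed, $\varphi=f_t$ only on $B\cap\Sigma_t$, and by Step~1 the path can leave the domain of $\varphi$ only if $\varphi\to0$. In the same way, $S_t^+$ corresponds to $\{\varphi'>f'_t\}$.

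Thus both $S_t^\pm$ are copies of the part of $B$ after time $t$, up to a distortion tending to zero as $t\to-\infty$. For almost every $t$, the set $B\cap\Sigma_t$ has area zero. Hence $|S|=2|B|$.

Now assign to each point of $S$ the component of $B$ containing the corresponding point. This assignment is locally constant, also across $B\cap\Sigma_t$. As $S$ is connected and $t$ is arbitrarily negative, $B$ is connected.

\emph{Step 5: conclusion.} Since $\operatorname{vol}(\Sph^5)=\pi^3$, we get from \eqref{EqVol} that
\[
  \operatorname{vol}(X)/\operatorname{vol}(\Sph^5)=|S|/2\pi^2\geq1-\eps_0.
\]
So $X$ is the unit sphere, and $|S|=2\pi^2$. The manifold $\ol B$ has curvature $1$, totally geodesic boundary and area $\pi^2$. It is therefore a hemisphere.

For every $t_0$, the set $B\cap\{t\geq t_0\}$ is compact, and hence so is $\ol\cR\cap\{t\geq t_0\}$. The boundary of $\cR$ consists of the past halves of the generators of $\cH$ and $\cH'$ through $B$. The flow of $\bT$ retracts $\ol\cR$ onto $\pa\cR$, which retracts onto $B$. So $\cR$ is simply connected.

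Let $W$ be the Weyl tensor, viewed as a $2$-form with values in skew endomorphisms. Over $B$, the metric $h$ is round and $\omega,\omega'$ are exact. After rescaling $\lambda$ and $\lambda'$, the connection \eqref{EqAffine} on either face of $\pa\cR$ is thus that of the de~Sitter horizon. So for tangent vectors $X,Y$, the endomorphism $W(X,Y)$ vanishes on the tangent hyperplane, in the sense of Remark~\ref{RmkWeak}. Being skew, it vanishes.

Apply Stokes' theorem on $\cR$ to the Bianchi identity of $g_j$ and pass to the limit. The boundary term tends to zero, so $d^\nabla(1_\cR W)=0$ weakly. By contraction, $1_\cR W$ is also divergence free. These are Maxwell's equations with values in a vector bundle, a symmetric hyperbolic system with Lipschitz coefficients. Our solution is bounded and has compact support in each region $t\geq t_0$. By uniqueness for weak solutions, it vanishes.
\end{proof}

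\section{Removal of singular points}
\label{SM}

We show that a singular point cannot be approached from one side by points with nearly the same final area.

\begin{thm}
\label{ThmRemove}
Let $P\in\cP_0$, and let $\eta$ be a generator starting on $N_0(P)$. Suppose that there are $P_j\in\cP$ with
\[
  P_j\to P,\qquad A(P_j)\to A(P),\qquad\eta(0)\notin\ol{P_j}.
\]
Then $P$ is not singular.
\end{thm}

By a \emph{limit along $\eta$}, we mean a limit spacetime with base points $\eta(t_j)$. It contains a limit horizon $\cH$ of $P$ through the limit of $\eta$. The proof has three steps.
\begin{enumerate}
\item Using the $P_j$, we show that $\cH$ is red-shifted and has area $2\pi^2$. See \S\ref{SsMA}.
\item Using the connectedness of $\cP_0$, we show that in \emph{every} limit along $\eta$, the horizon $\cH$ bounds a static region of de~Sitter space. See \S\ref{SsMS}.
\item We improve the $C^1$ convergence to convergence in a high norm, so that Theorem~\ref{ThmRing} applies. See \S\ref{SsMH}.
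\end{enumerate}

\subsection{Red-shift and final area}
\label{SsMA}

\begin{lemma}
\label{LemmaAlong}
In every limit along $\eta$, the horizon $\cH$ has area $\lim_{t\to\infty}|N_t|\geq A_*$. The estimate \eqref{EqRedshift} holds on $\eta$, and on $\cH$ with a constant independent of the limit.
\end{lemma}

\begin{proof}
The sets $N_t$ are connected, have bounded diameter and contain $\eta(t)$. So their limits lie in $\cH$, and the weak convergence of $\mu_P$ gives $|S|\geq\lim|N_t|$.

Conversely, transplant a thin collar of $\cH_0$ to $\Sigma_{t_j}$. One of its boundary components lies in $P$. The other lies outside $\ol P$ and meets $I^+(\eta(t_j-1))$. It therefore lies over $O_{t_j}$, as in the proof of Lemma~\ref{LemmaOuter}. So every normal segment of the collar meets $N_{t_j}$, and $\lim|N_t|\geq|S|$. The lower bound $A_*$ follows from Proposition~\ref{PropLower} and Lemma~\ref{LemmaOuter}.

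By Lemma~\ref{LemmaThree} and compactness, $\max(E(t-T_0),E(t+T_0))\geq3E(t)$ on $\eta$ for all large $t$. If $E(t+T_0)<E(t)$ for all large $t$, then $E$ decays exponentially, and $\eta$ is incomplete. So $E(t+T_0)\geq E(t)$ for some large $t$. From then on, $E$ grows by a factor of at least $3$ in each step of length $T_0$. This gives \eqref{EqRedshift} on $\eta$. It passes to the limit of $\eta$, and to the other generators of $\cH$ by \eqref{EqStructure}.
\end{proof}

\begin{lemma}
\label{LemmaFull}
We have $\lim_{t\to\infty}|N_t|=2\pi^2$.
\end{lemma}

\begin{proof}
The height $u_j$ of $\eta$ above $P_j$ is positive, and it tends to $0$ on bounded intervals as $j\to\infty$. Fix a small $\delta>0$. By Lemmas~\ref{LemmaEscape} and~\ref{LemmaAlong}, $u_j$ reaches $\delta$ at a first time $t_j$. We have $t_j\to\infty$, and $u_j(t)\leq Ce^{-c(t_j-t)/2}$ for $t\leq t_j$.

The sequence $(P_j,t_j)$ is pinched. Indeed, for fixed $t_0$ and $T$,
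\[
  \liminf_jA_{P_j}(t_j-T)\geq\lim_j\int_{t_0}^{t_0+1}A_{P_j}\geq A_P(t_0),
\]
while $A_{P_j}(t_j+T)\leq A(P_j)\to A(P)$.

Take a limit at $\eta(t_j)$. Projecting the past half of $\eta$ along $\bT$ onto the limit of $\pa P_j$ gives a curve in a limit horizon $\cH'$. The generator $\eta$ of $\cH$ is asymptotic to $\cH'$ in the past, and it has height $\delta$ at $t=0$. So $\cH'\neq\cH$, and Theorem~\ref{ThmRigid} applies.
\end{proof}

Since $A_P\leq2\pi^2$, Lemma~\ref{LemmaFull} and \eqref{EqDensity} show that at late times every point of $\pa P$ is close to the outer horizon. Thus, in each limit along $\eta$, all of $\pa P\cap\{|t-t_j|\leq T\}$ converges to $\cH$.

A null geodesic in $\cH$ is a generator. By compactness, there are therefore $T_1$ and $\delta_1>0$ such that $E$ doubles along any late segment of duration $T_1$ of a null geodesic staying within distance $\delta_1$ of $\pa P$. Decreasing $c$, we conclude:
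\begin{equation}
\label{EqNearby}
  \text{\eqref{EqRedshift} holds on all null geodesic segments in $V$ within distance $\delta_1$ of $\pa P$.}
\end{equation}

\subsection{Convergence to the static region}
\label{SsMS}

In the coordinates $s=-\log\tau$ and $y=x/\tau$, the de~Sitter metric is
\[
  g_\dS=-ds^2+|dy-y\,ds|^2.
\]
The static region is $|y|<1$, and the cosmological horizon is $|y|=1$.

\begin{lemma}
\label{LemmaStatic}
In every limit along $\eta$, the horizon $\cH$ bounds a region $\cS\subset\ol{P_\infty}$ isometric to $\{|y|\leq1\}$. The isometry and its inverse satisfy uniform $C^{2,1}$ bounds, up to translations in $s$.
\end{lemma}

\begin{proof}
\emph{A second horizon at every time.} For $P'\in\cP_0$, let $d_T(P')$ be the largest height of a point of $\ol P\cap\{0\leq t\leq T\}$ above $P'$, or of a point of $\ol{P'}\cap\{0\leq t\leq T\}$ above $P$. This is continuous in $P'$ and vanishes at $P$. For $T\geq1$, it equals $\delta_0$ when $Z(P')=Z(P)+\ell/2$. Fix a small $\delta>0$. Since $\cP_0$ is connected, there is $P'_T$ with $d_T(P'_T)=\delta$.

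Apply Lemma~\ref{LemmaEscape} and \eqref{EqNearby} to those generators of either horizon that lie outside the closure of the other past set. This shows that the heights at time $t\leq T$ are at most $C\delta e^{-c(T-t)/2}$. In particular, the height $\delta$ is attained at a time $T-O(1)$. It also shows that $A_{P'_T}(T/2)\to2\pi^2$ as $T\to\infty$. So $(P'_T,T)$ is pinched.

In a limit at $\eta(T)$, we thus obtain a limit horizon $\cH'$ of the $P'_T$ which is asymptotic to $\cH$ in the past. Suppose that $\cH'=\cH$. Then $\cH'$ has area $2\pi^2$, so by \eqref{EqDensity} it accounts for all of $\pa P'_T$ near time $T$. The heights there would tend to $0$, which is false. Hence $\cH'\neq\cH$.

Now let $t_j\to\infty$ be arbitrary. Use $T=t_j+i$ for $i=1,2,\dots$, and pass to a diagonal subsequence. In the limit at $\eta(t_j)$, we obtain horizons $\cH'_i$ converging to $\cH$ on bounded time intervals. Theorem~\ref{ThmRigid} gives regions $\cR_i\subset P_\infty$. By Lemma~\ref{LemmaMeet}, $\cR_i$ extends up to time $i-O(1)$.

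Let $\cS^\circ$ be the component of $M_\infty\setminus\cH$ on the past side of $\cH$, and put $\cS=\cS^\circ\cup\cH$. Since $\pa\cR_i\subset\cH\cup\cH'_i$, each compact subset of $\cS^\circ$ lies in $\cR_i$ for large $i$. So $\cS^\circ$ lies in $P_\infty$, has constant curvature $1$, and has trivial developing holonomy.

\emph{Identification of $\cS$.} The developing map into de~Sitter space extends to $\cH$ and takes it into a cosmological horizon. Hence $h$ has curvature $1$ and $\omega$ is closed. As $|S|=2\pi^2$, we have $S=\Sph^3$, and we can rescale $\lambda$ so that $\omega=0$. By \eqref{EqAffine}, $\lambda$ then has Hessian $-\lambda h$. After composing with an isometry, the developing map therefore takes $\cH$ onto $\{|y|=1\}$, with $\lambda=e^s$.

Fix $t$. The slice $\cS\cap\Sigma_t$ is complete and is immersed as a spacelike hypersurface. Where its image lies in $|y|\leq1$, the projection to $y$ is a local diffeomorphism, because $\pa_s$ is causal there. Lift the inward radial segments of the unit ball to the slice, starting on $\cH_t$.

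Along a spacelike radial curve, $g_\dS\leq d|y|^2/(1-|y|^2)$. So the lifts have length at most $\pi/2$. The function $s$ stays bounded on each of them, and it decreases by at most $\log2$. They cannot return to $\cH_t$, where $|y|=1$. Hence they all reach $y=0$, and by continuity they end at the same point. Thus the component of the slice containing $\cH_t$ is a graph over the closed unit ball. These graphs increase with $t$ and exhaust $\{|y|\leq1\}$, which gives the isometry.

Finally, along $\cH$, the derivative $Ls=E/f_t$ is bounded above and below, and $d\log f_t$ is bounded. So the differential of the isometry is bounded there. The functions $e^s$ and $y^i$ solve the linear equation $\nabla^2F=-Fg$. This propagates the bound along the lifts. Higher derivatives are controlled by the transformation law of the Christoffel symbols.
\end{proof}

\subsection{Higher regularity; conclusion of the proof}
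\label{SsMH}

So far, the curvature is only known to be bounded. Since we now control the metric in $C^1$ for all late times, the red-shift has time to damp its high frequencies.

We shall choose an integer $n$, then $\delta>0$, and then an integer $T$. Put
\[
  \cD=\bigl\{0\leq s\leq T,\ |y|\leq1+\delta e^{(s-T)/2}\bigr\}.
\]
Extend the coordinates of Lemma~\ref{LemmaStatic} to a uniform collar of $\cH$, with uniform $C^{2,1}$ bounds, and transplant them to $M$. By compactness, for every large $t$ we obtain a chart on $M$ covering $\cD$, with $s(\eta(t))=0$. In it, $g$ is uniformly bounded in $C^{1,1}$, and
\begin{equation}
\label{EqClose}
  |g-g_\dS|\leq C(|y|-1)_+^2+o(1),\qquad|\pa(g-g_\dS)|\leq C\delta+o(1).
\end{equation}
Here $o(1)$ refers to $t\to\infty$, and constants do not depend on $\delta$ or $T$. The $g_\dS$-norm squared of the conormal of the lateral boundary of $\cD$ is at most $-c(|y|-1)$. So for small $\delta$ and large $t$, this is a spacelike future boundary for $g$. Define
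\[
  Y_i(t)=\sum_{j\leq n+1}\|\nabla^jW\|^2_{L^2(\cD\cap\{i\leq s\leq i+1\})},\qquad0\leq i<T.
\]

\begin{lemma}
\label{LemmaEnergy}
If $n$ is large and $\delta$ is small, then $\sum_ie^iY_i\leq CY_0+o(1)$.
\end{lemma}

\begin{proof}
The Bianchi identities give a wave equation $\Box W=W*W+c\,W$, where $\Box=\nabla^\mu\nabla_\mu$. Put
\[
  \cL=\sum_{j\leq n}|\nabla^jW|+\sum_{i+j\leq n}|\nabla^iW||\nabla^jW|.
\]
Commuting covariant derivatives, we get $\Box\nabla^nW=O(\cL)$. Also, $\nabla^{n+1}W$ is symmetric in its derivative slots up to $O(\cL)$.

Use the frame $e_0=\pa_s+y\cdot\pa_y$, $e_i=\pa_{y^i}$. For $g_\dS$, it is orthonormal, and
\[
  \nabla_{e_0}e_\mu=0,\qquad\nabla_{e_i}e_0=e_i,\qquad\nabla_{e_i}e_j=\delta_{ij}e_0.
\]
Let $v$ be the collection of those frame components of $\nabla^nW$ in which all $n$ derivative slots are spatial. By the wave equation, two slots $e_0$ can be traded for spatial ones. Hence
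\begin{equation}
\label{EqAll}
  |\nabla^{n+1}W|\leq C(|\pa v|+\cL).
\end{equation}

Now apply the scalar wave operator to $v$. Second derivatives of the frame are bounded and contribute $O(\cL)$. Differentiating the frame once in a derivative slot $e_j$ gives $2(\nabla_{e_j}\nabla^nW)(\dots,e_0,\dots)$. By symmetry, this is $2e_0v+O(\cL)$. There are $n$ such slots. The four slots of $W$ contribute a multiple of $\pa v$ which is bounded independently of $n$. The deviation \eqref{EqClose} from $g_\dS$ contributes $O(\delta|\nabla^{n+1}W|)$. For $\tilde v=e^{ns}v$, the term $2ne_0v$ cancels, and we obtain
\[
  |\Box\tilde v|\leq C_0|\pa\tilde v|+Ce^{ns}\bigl(\delta|\nabla^{n+1}W|+\cL\bigr),
\]
with $C_0$ independent of $n$.

Fix $n\geq k_0+5$ large compared to $C_0$. Use the multiplier $e^{-(2n-1)s}e_0$ on $\cD\cap\{s\geq s_0\}$, and average over $s_0\in[0,1]$. The future boundary terms have a good sign, and the derivative of the weight absorbs the term $C_0|\pa\tilde v|$. With \eqref{EqAll}, we get for small $\delta$
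\begin{equation}
\label{EqEnergy}
  \int_\cD e^s|\nabla^{n+1}W|^2\leq CY_0+C\int_\cD e^s\cL^2.
\end{equation}

It remains to absorb $\cL$ on each unit slab. These slabs are uniformly Lipschitz domains. As $W$ is bounded, the Gagliardo--Nirenberg inequalities give, for any $\vartheta>0$,
\[
  \|\cL\|_{L^2}^2\leq C\sum_{j\leq n}\|\nabla^jW\|^2_{L^2}\leq\vartheta Y_i+C_\vartheta\|W\|^2_{L^2}.
\]
These inequalities follow by iterating the one between derivatives of orders $0$, $1$ and $2$. They therefore need only the $C^{1,1}$ bound on $g$.

The part $|y|\geq1$ of the slab has width at most $\delta$, so it contributes at most $C\delta\|W\|_{H^1}^2$ to $\|W\|^2_{L^2}$. On the part $|y|\leq1$, we have $W\to0$ in $H^{-1}$, since $g\to g_\dS$ in $C^1$ there. By interpolation, this part contributes at most $\delta\|W\|^2_{H^1}+o(1)$. Thus $\|W\|^2_{L^2}\leq C\delta Y_i+o(1)$. Choosing first $\vartheta$ and then $\delta$ small, the lemma follows from \eqref{EqEnergy}.
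\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRemove}]
Given a large $t$, let $t'$ be the time at which $\eta$ reaches $s=T-2$. In any limit, the charts for $t$ and $t'$ identify the same region $\cS$ with $\{|y|\leq1\}$. On $\cS$, they therefore differ by a rotation and a translation in $s$. On the collar, they are uniformly bi-Lipschitz to each other.

The first slab of the new chart extends beyond $|y|=1$ by only $O(\delta e^{-T/2})$. For large $T$ and $t$, it is thus contained in the last three slabs of the old chart. Lemma~\ref{LemmaEnergy} gives
\[
  Y_0(t')\leq Ce^{-T}Y_0(t)+o(1).
\]
Fix $T$ with $Ce^{-T}\leq\frac12$. Each $Y_0(t)$ is finite, because $(M,g)$ is smooth. Hence $Y_0\to0$ along the sequence $t,t',t'',\dots$, and then all $Y_i\to0$. By the Sobolev inequality, $\nabla^jW\to0$ uniformly on $\cD$ for $j\leq k_0+2$.

Let $p\in P$ be the point $s=T-\frac32$, $y=0$. In de~Sitter space, consider the ball $\{s=T-\frac32,\ |y|\leq1+\delta/10\}$. It lies in a normal neighborhood of $p$, and the geodesics joining it to $p$ stay in the interior of $\cD$. Transplant this ball to $M$ using normal coordinates at $p$. By the Jacobi equation, $g$ converges to $g_\dS$ in $C^{k_0+1}$ in these coordinates. So both fundamental forms of the transplanted ball converge to $dy^2$ in $C^{k_0}$.

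The ball is $C^1$-close to a level set of $s$, so it is acausal within $\cD$. A past directed causal curve can leave $\cD$ only through $s=0$. There the time function is smaller than on the ball, if $T$ was chosen large. Hence the ball is acausal in $M$.

Theorem~\ref{ThmRing} now shows that all future inextendible causal curves from $p$ end on $I^+$. If $P_{q_i}\to P$, then $p\in P_{q_i}$ for large $i$, so $q_i$ is the endpoint of such a curve. By \eqref{EqEndpoints}, the $q_i$ have an accumulation point in $I^+$. Thus $P$ is not singular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We have assumed that $(M,g)$ is uniformly censored over $\Omega$. By Proposition~\ref{PropSingular}, for each $c\in(0,\ell)$ there is a singular $P_c\in\cP_0$ with $Z(P_c)=c$. Consider the points $(P_c,A(P_c))$ in the second countable space $\cP\times\R$.

If such a point is not a limit of points with smaller parameter, then $c$ is the least parameter occurring in some basic open set. This happens for only countably many $c$. So there are $c$ and $c_j<c$ with $P_{c_j}\to P_c$ and $A(P_{c_j})\to A(P_c)$. By the continuity of $Z$, we have $c_j\to c$.

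Choose $x\in Q_0(P_c)$ with $z(x)=c$. Then $x\in N_0(P_c)$, and $x\notin\ol{P_{c_j}}$ for large $j$. Apply Theorem~\ref{ThmRemove} to a generator from $x$. It shows that $P_c$ is not singular, which is a contradiction.
\end{proof}

\end{document}
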